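\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\begin{document}

\begin{center}
{\Large\bf Equidistribution at the essential minimum\\ for curves in abelian varieties}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let a curve of genus at least two be mapped non-constantly to an abelian variety over a number field. We prove that the Galois orbits of points whose N\'eron--Tate heights tend to the essential minimum are equidistributed at every place. Equality in Zhang's inequality is not assumed, and the value of the essential minimum is not needed. The limit is the unique solution of a convex extremal problem for vector measures indexed by the places. Uniqueness follows from an energy estimate for the infinitely many Lagrange multipliers of this problem, together with a rigidity theorem for potentials of rapidly decreasing atoms.
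\end{abstract}

\section{Introduction}

Equidistribution of points of small height was discovered by L.~Szpiro, E.~Ullmo and S.~Zhang \cite{SUZ} for abelian varieties and by Yu.~Bilu \cite{Bi} for tori. With its help Ullmo \cite{U} and Zhang \cite{Z98} proved Bogomolov's conjecture: on a curve of genus at least two in its Jacobian, the N\'eron--Tate height has a positive essential minimum. Their argument is by contradiction. It does not say how the points approaching this positive minimum are distributed.

The general theorem of X.~Yuan \cite{Y} requires equality in Zhang's lower bound for the essential minimum. Such equality forces the essential and absolute minima to coincide (see \cite{BS}), so it fails for every curve of genus at least two embedded in its Jacobian by means of one of its points. Beyond that case, equidistribution is known for suitable toric heights \cite{BPRS} and on semiabelian varieties \cite{Ku}, and it can fail even on $\mathbb P^1$ \cite{BPRS}. F.~Balla\"y and M.~Sombra \cite{BS} unified these results by a general criterion. As explained in \cite{BMQS}, that criterion is hard to apply elsewhere because it presupposes knowledge of the essential minimum. We know of no earlier proof of equidistribution for a curve in its Jacobian when Zhang's inequality is strict.

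We shall settle the question for curves in arbitrary abelian varieties. Let $K$ be a number field, $X/K$ a smooth projective geometrically connected curve of genus $\gamma\geqslant2$, and $\iota:X\to A$ a non-constant morphism to an abelian variety over $K$. Fix an ample symmetric line bundle $\mathcal L$ on $A$ with N\'eron--Tate height $\hat h$, and put
\[
L:=\iota^*\mathcal L,\qquad \ell:=\deg L,\qquad h:=\ell^{-1}\,\hat h\circ\iota .
\]
The {\it essential minimum\/} $\lambda$ is the least lower limit of $h(x_n)$ over sequences of distinct points of $X(\overline K)$. Such a sequence is {\it small\/} if $h(x_n)\to\lambda$.

For each place $v$ fix an embedding $\overline K\to\mathbb C_v$. Let $X_v$ be the Riemann surface or the Berkovich curve attached to $X$ over $\mathbb C_v$. We identify a closed point $P$ of $X$ with a Galois orbit of cardinality $d_P$, and write $\eps_P$ for its counting measure on $X_v$. Our main result (Theorem~\ref{th:equi}) provides probability measures $\mu_v$ such that the orbits $P_n$ of {\it every\/} small sequence satisfy
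\[
d_{P_n}^{-1}\,\eps_{P_n}\to\mu_v\quad\mbox{vaguely on $X_v$, for every place $v$.}
\]

The approach is modelled on N.~Zorii's treatment \cite{Zo} of the Gauss variational problem for infinite dimensional vector measures. There a family of measures is regarded as a single point of a pre-Hilbert space. The vague topology supplies limits, while the energy semimetric identifies them and prevents mass from escaping. Our kernels and constraints are different, so we borrow this scheme and not the theorems of \cite{Zo}. It leads to three steps.

First, the cluster points of small sequences minimize a linear functional over a convex class of vector measures $\xi$, on which a strictly concave form $\la\xi,\xi\ra$ is nonnegative. Two different minimizers would give one with $\la\xi,\xi\ra>0$.

Second, the problem has one Lagrange multiplier $a_Q$ for each closed point $Q$. If $\la\xi,\xi\ra>0$, the multipliers lose no mass in the limit, and a Bessel-type inequality gives
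\[
\sum_{a_Q>0}\frac{d_Q}{\log(2/a_Q)}<\infty
\]
(see Lemma~\ref{lem:bessel}). Moreover, at each archimedean place $\xi$ is carried by the set where the weighted potential of these atoms is least.

Third, that set is polar (see Theorem~\ref{th:rigid}), which is incompatible with finite energy.

Several ingredients come from earlier work. Energy proofs of equidistribution and regularization by small circles are taken from \cite{BR2,FRL}. The linear programming viewpoint goes back to C.\,J.~Smyth \cite{Smy} and was completed on the line in \cite{Sm,BMQS}; the duality theorem we need is Balla\"y's \cite{Ba}. B.~Orloski, N.~Sardari and A.~Smith \cite{OSS} combined multipliers with strict concavity to obtain uniqueness in the trace problem with {\it finitely many\/} constraints. The splitting in Lemma~\ref{lem:dual} is an analogue of a Zariski decomposition (cf.~\cite{Mo}). The last step adapts the classical Schwarz reflection to Borel series by means of B.~Fuglede's finely holomorphic functions.

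\section{Preliminaries: Green kernels, small sections, fine topology}\label{sec:prel}

We may replace $K$ by a finite Galois extension $K'$. Indeed, the normalized measure of an orbit over $K$ is an average of $[K':K]$ normalized measures of orbits over $K'$, all of the same height. We therefore assume that $X$ has a split strictly semistable model.

For finite $v$, let $Y_v\subset X_v$ be its skeleton and $\pi_v:X_v\to Y_v$ the retraction. For archimedean $v$, let $Y_v:=X_v$ and $\pi_v:={\rm id}$. Put $n_v:=[K_v:\mathbb Q_v]/[K:\mathbb Q]$.

\subsection{Green kernels}

Let $J$ be the Jacobian of $X$, and $(\cdot,\cdot)$ the N\'eron--Tate scalar product on $J(\overline K)\otimes\mathbb R$. The space $W:=J(K)\otimes\mathbb R$ is finite dimensional. Let $w(x)$ be the class of $x-K_X/(2\gamma-2)$, and put
\[
H(x):=\frac{|w(x)|^2}{2\gamma},\qquad w_P:=\sum_{x\in P}w(x)\in W,\qquad H_P:=\sum_{x\in P}H(x).
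\]
By Northcott's theorem, only finitely many $P$ have $d_P+H_P$ below a given bound.

Zhang's admissible pairing \cite{Z93} (see also \cite[Appendix]{Y2} and, for graphs, \cite{BR}) provides symmetric Green functions $g_v$ on $X_v$ and kernels $\kappa_v$ on $Y_v$ with the following properties.
\begin{itemize}
\item[(G$_1$)] For archimedean $v$, $g_v=\kappa_v$ is Arakelov's Green function up to an additive constant. Thus $\kappa_v(x,y)+\log|x-y|$ is smooth in local coordinates, and $\Delta\kappa_v(\cdot,y)=2\pi(\omega_v-\eps_y)$ with a smooth probability measure $\omega_v$.
\item[(G$_2$)] For finite $v$, $g_v(x,y)=i_v(x,y)+\kappa_v(\pi_vx,\pi_vy)$. Here $\kappa_v$ is continuous, and $i_v(x,y)\geqslant0$ is the length of the common part of the paths from $x$ and $y$ to $Y_v$. For almost all $v$, $Y_v$ is a point and $\kappa_v=0$.
\item[(G$_3$)] Write $\kappa_v(\mu,\nu):=\iint\kappa_v\,d\mu\,d\nu$. Probability measures $\mu\ne\nu$ of finite energy on $Y_v$ have finite mutual energy, and $\kappa_v(\mu-\nu,\mu-\nu)>0$.
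\item[(G$_4$)] For distinct $x,y\in X(\overline K)$,
\[
\sum_vn_v\,g_v(x,y)=H(x)+H(y)-(w(x),w(y)),
\]
each term on the left being averaged over the Galois orbit of the pair.
\end{itemize}
Property (G$_4$) combines the Hodge index theorem with the adjunction formula. It fixes the normalization of $(\cdot,\cdot)$, and a constant has been absorbed into one archimedean $g_v$.

\subsection{The external field. Small sections}

The bundle $L$ carries a canonical semipositive adelic metric with height $\ell h$ \cite{Z95}. At an archimedean place its curvature is the pull-back of a translation invariant K\"ahler form. At a finite place its curvature is supported by $Y_v$ \cite{Gu}. Hence the logarithm of its ratio to an admissible metric is harmonic, and so constant, on each residue disc, and it factors through $\pi_v$.

Consequently there are continuous functions $f_v$ on $Y_v$, smooth for archimedean $v$ and zero for almost all $v$, with the following property. If $s\ne0$ is a section of $L^m$ and ${\rm div}(s)=m\ell\sum a_QQ$, then
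\begin{equation}\label{eq:metric}
-\frac1{m\ell}\log\|s\|_v=\sum_Qa_Q\,g_v(\cdot,\eps_Q)+f_v\circ\pi_v+c_v(s),
\end{equation}
where the $c_v(s)$ are constants, almost all zero. We fix a finite set $S$ of places, containing the archimedean ones, outside which $Y_v$ is a point and $\kappa_v=f_v=0$.

Let $w_0\in W$ be the class of $L/\ell-K_X/(2\gamma-2)$, so that $\sum a_Qw_Q=w_0$. Sum (\ref{eq:metric}) over an orbit $P$ outside ${\rm div}(s)$ and over all places, and use (G$_4$). For $x\in P$ this gives
\begin{equation}\label{eq:height}
d_P\,h(x)=H_P-(w_P,w_0)+\sum_{v\in S}n_v\int f_v\circ\pi_v\,d\eps_P
\end{equation}
up to the summand $d_P\bigl[\sum a_QH_Q+\sum n_vc_v(s)\bigr]$. The bracket is therefore independent of $s$. Adding a constant to one archimedean $f_v$, we arrange that
\begin{equation}\label{eq:const}
\sum_Qa_QH_Q+\sum_vn_vc_v(s)=0,
\end{equation}
and then (\ref{eq:height}) holds exactly for all $P$.

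The next statement is the case we need of the equality between the essential minimum and the asymptotic maximal slope.

\begin{theorem}[Balla\"y \cite{Ba}]\label{th:ballay}
For every $t<\lambda$ there are $m\geqslant1$ and a nonzero section $s$ of $L^m$ such that
$\sum_vn_v\log\sup_{X_v}\|s\|_v\leqslant-m\ell t$.
\end{theorem}

\subsection{Fine topology}

The fine topology on a Riemann surface is the coarsest one making all local subharmonic functions continuous. A {\it fine domain\/} is a finely open, finely connected set. A function is {\it finely holomorphic\/} if each point has a compact fine neighborhood on which it is a uniform limit of functions holomorphic near that neighborhood. We use the following facts from \cite{DL,F1,F2,F3,F4}.
\begin{itemize}
\item[(F$_1$)] The fine topology is locally connected. Nonempty finely open sets have positive area. A union of finely open sets differs from a countable subunion by a polar set. Ordinary domains are fine domains, and removing a polar set from a fine domain leaves a finely dense fine domain. Plane fine domains are polygonally connected.
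\item[(F$_2$)] Finely holomorphic functions are continuous for the fine topologies on both sides, and are stable under composition. Under a non-constant one on a fine domain, preimages of polar sets are polar. In particular, one that vanishes on a nonpolar set vanishes identically.
\item[(F$_3$)] In a disc, fix a point, a polar set, a subharmonic function, and countably many finely open sets. Almost every open ray from the point misses the polar set and meets each of the finely open sets in a relatively open set. On almost every such ray the function is locally absolutely continuous, with derivative given by its distributional gradient.
\end{itemize}

\section{Vector measures; their pairing and regularization}

\subsection{Semimetric space of vector measures}

Let $\mathfrak M$ consist of all $\xi=\bigl((\mu_v)_{v\in S},w_\xi,H_\xi\bigr)$, where the $\mu_v$ are positive measures on $Y_v$ of a common mass $|\xi|$, and
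\[
w_\xi\in W,\qquad H_\xi\geqslant0,\qquad|w_\xi|^2\leqslant2\gamma\,|\xi|\,H_\xi .
\]
We call these $\xi$ {\it vector measures}. They form a convex cone. The {\it vague topology\/} on $\mathfrak M$ is the product of the vague topologies with the usual ones for $w_\xi$ and $H_\xi$. The sets $\{|\xi|+H_\xi\leqslant C\}$ are compact and metrizable.

For $\xi$ as above and $\eta=((\nu_v),w_\eta,H_\eta)$, put
\[
\la\xi,\eta\ra:=|\eta|H_\xi+|\xi|H_\eta-(w_\xi,w_\eta)-\sum_{v\in S}n_v\kappa_v(\mu_v,\nu_v)\in[-\infty,\infty).
\]
Since the kernels are lower semicontinuous, this pairing is jointly upper semicontinuous. We say that $\xi$ has {\it finite energy\/} if $\la\xi,\xi\ra>-\infty$.

On vector measures of mass one and finite energy, (G$_3$) gives a semimetric
\begin{align}
\|\xi-\eta\|^2&:=|w_\xi-w_\eta|^2+\sum_{v\in S}n_v\kappa_v(\mu_v-\nu_v,\mu_v-\nu_v)\notag\\
&\phantom{:}=2\la\xi,\eta\ra-\la\xi,\xi\ra-\la\eta,\eta\ra.\label{eq:norm}
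\end{align}
Its topology is called {\it strong}. If $\xi$ and $\eta$ have finite energy, $|\xi|=1$ and $|\eta|>0$, then (\ref{eq:norm}) applied to $\xi$ and $\eta/|\eta|$ yields
\begin{equation}\label{eq:hodge}
\la\xi,\eta\ra\geqslant\frac{|\eta|}2\la\xi,\xi\ra+\frac{\la\eta,\eta\ra}{2|\eta|}.
\end{equation}

\subsection{Closed points and their regularization}

We identify a closed point $P$ with $\bigl((\pi_{v*}\eps_P),w_P,H_P\bigr)\in\mathfrak M$, and write
\[
I(P):=\sum_{v\ {\rm finite}}n_v\sum_{x,y\in P,\ x\ne y}i_v(x,y)\geqslant0 .
\]
The letters $C$ and $c$ denote positive constants independent of the closed points and radii involved.

Fix finite atlases on the archimedean $Y_v$. Attach to each $x$ a chart containing the coordinate disc $D(x,r_1)$, where $r_1<1/2$ is fixed. For $r\leqslant r_1$, let $\eps_x^r$ be the uniform probability measure on $\partial D(x,r)$. By (G$_1$) and Jensen's formula,
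\begin{align}
\kappa_v(y,\eps_x^r)&=\kappa_v(y,x)-\log^+\frac r{|y-x|}+O(r^2)\qquad(y\ne x),\label{eq:jensen}\\
\kappa_v(y,\eps_x^r)&\leqslant C\log(1/r)\qquad\mbox{for all }y,\label{eq:self}
\end{align}
where the term $\log^+$ is zero for $y\notin D(x,r)$. Let $P^r$ be obtained from $P$ by replacing each $\eps_x$ by $\eps_x^r$ at the archimedean places. It has finite energy.

\begin{lemma}\label{lem:gram}
If $P\ne Q$, then $\la P,Q\ra\geqslant0$. For every finite sum $\zeta=\sum t_QQ^{r_Q}$ with $t_Q\geqslant0$ and $r_Q\leqslant r\leqslant r_1$,
\begin{equation}\label{eq:gram}
\la\zeta,\zeta\ra\geqslant\sum_Qt_Q^2\bigl[I(Q)-CH_Q-Cd_Q\log(1/r_Q)\bigr]-Cr^2|\zeta|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Summing (G$_4$) over $P\times Q$ shows that $\la P,Q\ra$ is the sum of the numbers $n_vi_v(x,y)\geqslant0$. Hence $\la P^{r_P},Q^{r_Q}\ra\geqslant-Cr^2d_Pd_Q$ by (\ref{eq:jensen}).

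Summing (G$_4$) over the ordered pairs of distinct points of $Q$ gives
\[
2d_QH_Q-|w_Q|^2=I(Q)-(2\gamma-2)H_Q+\sum_{v\in S}n_v\sum_{x\ne y}\kappa_v(\pi_vx,\pi_vy).
\]
In the energy of $Q^{r_Q}$, estimate the terms with $x\ne y$ by (\ref{eq:jensen}). Estimate those with $x=y$ by (\ref{eq:self}), or by continuity of $\kappa_v$ if $v$ is finite. This yields
\[
\la Q^{r_Q},Q^{r_Q}\ra\geqslant I(Q)-CH_Q-Cd_Q\log(1/r_Q)-Cr^2d_Q^2 .
\]
Adding these estimates proves (\ref{eq:gram}).
\end{proof}

\section{Minimal height problem. Statements on uniqueness and convergence}

Define a vaguely continuous linear functional on $\mathfrak M$ by
\[
G(\xi):=H_\xi-(w_\xi,w_0)+\sum_{v\in S}n_v\int f_v\,d\mu_v .
\]
By (\ref{eq:height}), $G(P/d_P)=h(x)$ for $x\in P$. For $|\xi|=1$, the difference $2G(\xi)-\la\xi,\xi\ra$ is a weighted energy of Gauss type with external field $((f_v),-w_0)$.

\begin{definition}
We call $\xi\in\mathfrak M$ {\it admissible\/} if $|\xi|=1$, $\la\xi,\xi\ra\geqslant0$, and $\la\xi,Q\ra\geqslant0$ for all closed points $Q$. It is {\it extremal\/} if, in addition, $G(\xi)=\lambda$. The class of extremal vector measures is denoted by $\mathcal G$.
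\end{definition}

By (\ref{eq:norm}), $\mathcal G$ is convex. We shall see in Sect.~\ref{sec:ext} that $\lambda$ is the minimum of $G$ over all admissible $\xi$.

\begin{problem}
Is the extremal vector measure unique?
\end{problem}

\begin{theorem}\label{th:unique}
The class $\mathcal G$ consists of a single element $\xi=((\mu_v),w_\xi,H_\xi)$, and $\la\xi,\xi\ra=0$.
\end{theorem}

For $v\notin S$, let $\mu_v$ be the unit mass at the point $Y_v$.

\begin{theorem}\label{th:equi}
Let $P_n$ be the orbits of a small sequence, and let $d_n:=d_{P_n}$. For every place $v$,
\[
d_n^{-1}\eps_{P_n}\to\mu_v\quad\mbox{vaguely on }X_v .
\]
The measure $\mu_v$ has finite energy if $v$ is archimedean, and is supported by the skeleton if $v$ is finite. Furthermore, $w_{P_n}/d_n\to w_\xi$, $I(P_n)=o(d_n^2)$, and $d_n^{-1}P_n^{1/d_n}\to\xi$ strongly.
\end{theorem}

\begin{corollary}
Let $v$ be a finite place and $F\subset\mathbb C_v$ a finite extension of $K_v$. There is $\epsilon>0$ such that only finitely many $x$ with all conjugates in $X(F)$ satisfy $h(x)\leqslant\lambda+\epsilon$.
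\end{corollary}

\begin{proof}
Otherwise the orbits of some small sequence would lie in the compact set $X(F)$, which is disjoint from the skeleton.
\end{proof}

\begin{remark}
The proof gives neither a formula for $\mu_v$ nor a rate of convergence. It does not extend as it stands to subvarieties of higher dimension.
\end{remark}

The two theorems are proved in Sections~\ref{sec:pf1} and~\ref{sec:pf2}, after the auxiliary results of Sections~\ref{sec:ext}--\ref{sec:rigid}.

\section{Extremal measures: existence and variational inequalities}\label{sec:ext}

\begin{lemma}\label{lem:exist}
Let $P_n$ be the orbits of a small sequence. Then $d_n\to\infty$, the sequence $P_n/d_n$ is vaguely relatively compact, and its cluster points belong to $\mathcal G$.
\end{lemma}

\begin{proof}
For $|\xi|=1$ we have $G(\xi)\geqslant H_\xi-C\sqrt{H_\xi}-C$. Thus $H_{P_n}/d_n$ is bounded, which gives relative compactness. Northcott's theorem gives $d_n\to\infty$.

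Let $\xi$ be the limit along a subsequence. Then $G(\xi)=\lambda$. By Lemma~\ref{lem:gram} and upper semicontinuity, $\la\xi,Q\ra\geqslant0$ for every $Q$. The vector measures $\xi_n:=d_n^{-1}P_n^{1/d_n}$ have the same limit, and (\ref{eq:gram}) gives
\begin{equation}\label{eq:disc}
\la\xi_n,\xi_n\ra\geqslant d_n^{-2}I(P_n)-Cd_n^{-1}\log d_n .
\end{equation}
Hence $\la\xi,\xi\ra\geqslant0$.
\end{proof}

For $\eta=((\nu_v),w_\eta,H_\eta)$ with $|\eta|=1$, define the {\it weighted potentials\/} and the {\it dual value\/} by
\[
p_v:=\kappa_v(\cdot,\nu_v)+f_v,\qquad\mathcal D(\eta):=\sum_{v\in S}n_v\min_{Y_v}p_v-H_\eta .
\]
For archimedean $v$, (\ref{eq:jensen}) shows that $\min p_v=\inf_{x,r}\int p_v\,d\eps_x^r$. Each of these integrals depends continuously on $\nu_v$. For finite $v$ the kernel itself is continuous. Therefore $\mathcal D$ is upper semicontinuous, and $\min p_v\leqslant C$ by (\ref{eq:self}).

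\begin{lemma}\label{lem:dual}
There exists $\eta\in\mathfrak M$ with $|\eta|=1$, $w_\eta=w_0$ and $\mathcal D(\eta)\geqslant\lambda$, of the form
\[
\eta=\sum_Qa_QQ+\rho,\qquad a_Q\geqslant0,\quad\rho\in\mathfrak M,\quad\la\rho,\rho\ra\geqslant0 .
\]
\end{lemma}

\begin{proof}
Take the sections given by Theorem~\ref{th:ballay} for $t=\lambda-1/n$. Let $\eta_n=\sum a_Q^nQ$ be their divisors, normalized to have mass one; then $w_{\eta_n}=w_0$. Restrict (\ref{eq:metric}) to $Y_v$, where $i_v$ vanishes, and use (\ref{eq:const}). We obtain $\mathcal D(\eta_n)\geqslant\lambda-1/n$, and hence
\begin{equation}\label{eq:tight}
\sum_Qa_Q^n(d_Q+H_Q)\leqslant C .
\end{equation}
Passing to a subsequence, assume that $\eta_n\to\eta$ and $a_Q^n\to a_Q$ for every $Q$. Then $\mathcal D(\eta)\geqslant\lambda$, and $\sum a_QQ$ converges in $\mathfrak M$ by Fatou's lemma.

Choose finite sets $F_n$ that exhaust the closed points so slowly that
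\[
\sum_{Q\in F_n}|a_Q^n-a_Q|(d_Q+H_Q)\to0 .
\]
Along a further subsequence, $\rho_n:=\sum_{Q\notin F_n}a_Q^nQ$ converges to some $\rho$, and $\eta=\sum a_QQ+\rho$.

By (\ref{eq:tight}) and Northcott's theorem, there are $r_n>0$ tending to zero such that $a_Q^n\leqslant r_n$ for all $Q\notin F_n$. The sums $\rho_n':=\sum_{Q\notin F_n}a_Q^nQ^{r_n}$ also tend to $\rho$. By (\ref{eq:gram}) and (\ref{eq:tight}), $\la\rho_n',\rho_n'\ra\geqslant-Cr_n\log(1/r_n)$. Upper semicontinuity gives $\la\rho,\rho\ra\geqslant0$.
\end{proof}

We fix this $\eta$ from now on, and denote by $E_v$ the closed set on which $p_v$ attains its minimum.

\begin{lemma}\label{lem:slack}
Every admissible $\xi$ satisfies $G(\xi)\geqslant\lambda$. If $\xi\in\mathcal G$, then $\mu_v$ is supported by $E_v$ for all $v\in S$, and $\la\xi,Q\ra=0$ whenever $a_Q>0$. If, moreover, $\la\xi,\xi\ra>0$, then $|\rho|=0$.
\end{lemma}

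\begin{proof}
If $|\rho|=0$, then $w_\rho=0$ and $\la\xi,\rho\ra=H_\rho\geqslant0$. Otherwise (\ref{eq:hodge}) applies. In both cases
\[
\la\xi,\rho\ra\geqslant|\rho|\,\la\xi,\xi\ra/2\geqslant0 .
\]
The kernels are bounded below, so the pairing with $\sum a_QQ$ can be taken term by term. Since $w_\eta=w_0$, the definitions give
\[
G(\xi)-\mathcal D(\eta)=\sum_Qa_Q\la\xi,Q\ra+\la\xi,\rho\ra+\sum_{v\in S}n_v\int(p_v-\min p_v)\,d\mu_v .
\]
Every term on the right is nonnegative. If $G(\xi)=\lambda$, the left side is at most zero, so every term vanishes.
\end{proof}

\section{Decay of the multipliers}

\begin{lemma}\label{lem:bessel}
Suppose some $\xi\in\mathcal G$ has $\delta:=\la\xi,\xi\ra>0$. Then $\nu_v=\sum a_Q\eps_Q$ for every archimedean $v$, and
\begin{equation}\label{eq:bessel}
\sum_{a_Q>0}\frac{d_Q}{\log(2/a_Q)}<\infty .
\end{equation}
\end{lemma}

\begin{proof}
The first assertion follows from $|\rho|=0$. Below we consider only those $Q$ with $a_Q>0$, and note that $a_Q\leqslant1$. Constants may depend on $\xi$.

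Let $v$ be archimedean and $x\in E_v$. By (\ref{eq:jensen}) and the smoothness of $f_v$,
\[
0\leqslant\int p_v\,d\eps_x^r-p_v(x)\leqslant Cr^2-\nu_v\bigl(D(x,r/2)\bigr)\log2 .
\]
Hence every point of $Q$ lies at distance at least $c\sqrt{a_Q}$ from $E_v$.

Put $r_Q:=ra_Q$, with $r>0$ small. The discs of radius $r_Q$ about the points of $Q$ then miss $E_v$, which supports $\mu_v$. Since $\la\xi,Q\ra=0$, relation (\ref{eq:jensen}) gives
\begin{equation}\label{eq:orth}
\la\xi,Q^{r_Q}\ra\leqslant Cr^2d_Q .
\end{equation}
On the other hand, the definition of the pairing and (\ref{eq:self}) give
\[
\la\xi,Q^{r_Q}\ra\geqslant H_Q-C\sqrt{d_QH_Q}-Cd_Q\log(1/r_Q).
\]
Comparing the two bounds, we get
\begin{equation}\label{eq:HQ}
H_Q\leqslant Cd_Q\log(1/r_Q).
\end{equation}

Take any nonempty finite set of such $Q$, and define
\[
\zeta:=\sum_Q\frac{Q^{r_Q}}{\log(1/r_Q)},\qquad m:=|\zeta|=\sum_Q\frac{d_Q}{\log(1/r_Q)} .
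\]
By (\ref{eq:gram}) and (\ref{eq:HQ}), $\la\zeta,\zeta\ra\geqslant-Cm-Cr^2m^2$. By (\ref{eq:orth}), $\la\xi,\zeta\ra\leqslant Cr^2m$. Substituting into (\ref{eq:hodge}) yields
\[
Cr^2m\geqslant\frac{\delta m}2-C-Cr^2m,
\]
with $C$ independent of $r$. Fix $r$ so that $2Cr^2\leqslant\delta/4$. Then $m\leqslant4C/\delta$ for every finite set, and (\ref{eq:bessel}) follows.
\end{proof}

\section{Minimum sets of potentials of rapidly decreasing atoms}\label{sec:rigid}

This section is purely analytic. We write $(a|b):=\sum a_k\overline{b_k}$ for $a,b\in\mathbb C^n$.

\begin{theorem}\label{th:rigid}
Let $Y$ be a compact Riemann surface of genus at least two, and $\iota:Y\to\mathbb C^n/\Lambda$ a non-constant holomorphic map to a complex torus. Let $\nu=\sum a_j\eps_{y_j}\ne0$, where the $y_j$ are distinct, $0<a_j\leqslant1$, and
\begin{equation}\label{eq:rapid}
\sum_j\frac1{\log(2/a_j)}<\infty .
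\end{equation}
Let $p:Y\to(-\infty,\infty]$ be such that, for every local lift $z$ of $\iota$, the function $U:=|z|^2-p$ is subharmonic with $\Delta U=2\pi\nu$. Then the set $E$ on which $p$ attains its minimum is polar.
\end{theorem}

\subsection{Auxiliary assertions}

\begin{lemma}\label{lem:borel}
There is a polar set $Z\subset Y$, containing the $y_j$, outside which $U$ is finite and $\partial U/\partial\tau$, in a local coordinate $\tau$, has a finely holomorphic representative $u$. Every point outside $Z$ has a compact fine neighborhood $N$ on which $u$ is Lipschitz and
\begin{equation}\label{eq:taylor}
U(y)-U(x)=2\,{\rm Re}\bigl[u(x)(y-x)\bigr]+O(|y-x|^2)\quad\mbox{uniformly for }x,y\in N .
\end{equation}
Moreover, $u=(z'|z)$ on $E\setminus Z$.
\end{lemma}

\begin{proof}
Cover $Y$ by finitely many coordinate discs of diameter less than one, and work in one of them. There $U$ is the sum of a harmonic function and $\sum a_j\log|\tau-y_j|$, taken over the atoms in the disc.

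By (\ref{eq:rapid}) we can choose positive $b_j\to\infty$ such that the numbers $\theta_j:=b_j/\log(2/a_j)$ are summable. The function $q:=\sum\theta_j\log|\tau-y_j|$ is subharmonic and not identically $-\infty$. Let $Z$ be the union, over the discs, of the polar sets $\{q=-\infty\}$.

If $q(x_0)>-M$, let $N$ be the intersection of $\{q\geqslant-M\}$ with a small closed disc about $x_0$. This is a compact fine neighborhood of $x_0$. All terms of $q$ are negative, so on $N$
\[
|\tau-y_j|\geqslant(a_j/2)^{M/b_j}\geqslant c\,a_j^{1/4}.
\]
Since (\ref{eq:rapid}) implies $\sum\sqrt{a_j}<\infty$, the series $\sum a_j|\tau-y_j|^{-2}$ converges uniformly on $N$. Hence $\frac12\sum a_j/(\tau-y_j)$ converges uniformly on $N$ to a Lipschitz function. Adding the derivative of the harmonic part defines $u$.

To obtain (\ref{eq:taylor}), apply $\log|1+t|\leqslant{\rm Re}\,t+|t|^2/2$ with $t=(y-x)/(x-y_j)$, and then again with $x$ and $y$ interchanged.

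Finally, a fine neighborhood of $x$ meets every open sector with vertex $x$ arbitrarily close to $x$. If $x\in E\setminus Z$, then (\ref{eq:taylor}) and the minimality of $p(x)$ force $u(x)=(z'(x)|z(x))$.
\end{proof}

Let $\widehat Y$ be a connected component of the fiber product of $Y$ and $\mathbb C^n$ over $\mathbb C^n/\Lambda$. It is a covering of $Y$, and the lift $z:\widehat Y\to\mathbb C^n$ is proper. We keep the notation $p$, $E$, $Z$ for pull-backs. On $\widehat Y$, the function $U=|z|^2-p$ is globally defined.

\begin{lemma}\label{lem:trap}
There is $M_0>0$ such that the image under $z$ of each component of the open set $\{p>M_0\}\subset\widehat Y$ has diameter at most one.
\end{lemma}

\begin{proof}
An arc along which $z$ varies by more than one projects to an arc in $Y$ of diameter at least $c$. That arc contains a subarc, lying in a chart, of logarithmic capacity at least $c'>0$. The potential $\int\log|\tau-y|^{-1}$ of the equilibrium measure of the subarc is bounded above by $\log(1/c')$. By Fubini's theorem, the mean of $p$ with respect to this measure is bounded by a constant $M_0$. So the arc cannot lie in $\{p>M_0\}$.
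\end{proof}

\subsection{Proof of Theorem~\ref{th:rigid}}

Normalize $\min p=0$, and suppose that $E$ is nonpolar. In the universal covering disc of $Y$, choose a relatively compact disc $B$ that maps onto $Y$. Let $\hat\tau\in\widehat Y$ be the image of $\tau\in B$, and pull $z$, $p$, $U$, $E$, $Z$ back to $B$. Fix $C_0$ with $|z|\leqslant C_0$ on $B$.

For $\tau\in B$ and $\sigma\in\widehat Y$, put
\[
\Phi(\tau,\sigma):=p(\tau)+p(\sigma)-|z(\tau)-z(\sigma)|^2=2\,{\rm Re}\,(z(\tau)|z(\sigma))-U(\tau)-U(\sigma).
\]
Off $Z$, the vanishing of its two partial derivatives is expressed by
\begin{align}
u(\tau)&=(z'(\tau)|z(\sigma)),\label{eq:one}\\
u(\sigma)&=(z'(\sigma)|z(\tau)).\label{eq:two}
\end{align}
For $\tau\in E\setminus Z$, both equations and $\Phi=0$ hold at $(\tau,\hat\tau)$. We shall continue these relations across $B$ and deduce a bound for $u$ that fails near an atom.

\medskip\noindent{\it Step 1: multiple solutions.}
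The right side of (\ref{eq:one}) is holomorphic in $(\tau,\bar\sigma)$, with $\bar\sigma$-derivative $b:=(z'(\tau)|z'(\sigma))$. Let $Z'\subset B$ consist of $Z$, the zeros of $z'$, and all $\tau$ for which (\ref{eq:one}) has a solution $\sigma$ with $b=0$. We claim that $Z'$ is polar.

The zero set of $b$ is the preimage of a compact analytic curve in $Y\times\overline Y$, where $\overline Y$ is the conjugate surface. Its vertical components lie over zeros of $z'$. The other components are images of countably many connected Riemann surfaces. Each of these is a covering of a finite branched covering of $B$, and so projects onto $B$.

On such a surface, the difference of the two sides of (\ref{eq:one}) is finely holomorphic off the preimage of $Z$. It is not identically zero: the right side is locally bounded, whereas $u$ is not essentially bounded near an atom, where $U=-\infty$. By (F$_1$) and (F$_2$), its zero set is polar, and so is the projection of that set to $B$. This proves the claim.

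\medskip\noindent{\it Step 2: sheets.}
Let $(\tau_1,\sigma_1)$ solve (\ref{eq:one}), with $\tau_1\notin Z'$. By the implicit function theorem, for $\tau$ in a fine domain $V_1\subset B\setminus Z'$ containing $\tau_1$, there is exactly one solution $\sigma=s(\tau)$ in a small coordinate disc about $\sigma_1$. Here $\overline{s(\tau)}$ is a holomorphic function of $(\tau,u(\tau))$. So $\bar s$ is finely holomorphic, and it is Lipschitz on a fine neighborhood of each point.

We call such an $s$ a {\it sheet}. Two sheets whose graphs meet coincide on a nonempty finely open set. Call a sheet {\it good\/} if it is non-constant and (\ref{eq:two}) holds wherever $s(\tau)\notin Z$.

For a non-constant sheet, $V_1\setminus s^{-1}(Z)$ is a fine domain by (F$_1$) and (F$_2$). On it, the complex conjugate of (\ref{eq:two}) is an equality between finely holomorphic functions of $\tau$. Hence a non-constant sheet is good as soon as (\ref{eq:two}) holds on a nonpolar set. In particular, a sheet that meets a good sheet is good.

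We next show that $\Phi(\tau,s(\tau))$ is constant on a good sheet. Take a point of $V_1\setminus s^{-1}(Z)$. Choose a fine neighborhood of it on which $s$ is Lipschitz and (\ref{eq:taylor}) holds, and which $s$ maps into a set where (\ref{eq:taylor}) holds as well. By (\ref{eq:one}) and (\ref{eq:two}), the increment of $\Phi(\tau,s(\tau))$ between two points $x,y$ of this neighborhood is $O(|x-y|^2)$. The function is therefore constant on segments there. By polygonal connectedness it is finely locally constant. Thus it is constant on $V_1\setminus s^{-1}(Z)$, and on all of $V_1$ by fine continuity.

For $\tau\in E\setminus Z'$, a sufficiently small sheet through $(\tau,\hat\tau)$ satisfies $s(x)=\hat x$ at all points $x\in E$ of its domain. By (F$_1$), countably many of these domains cover $E\setminus Z'$ up to a polar set. One of them must meet $E$ in a nonpolar set. This gives a good sheet $s_0$ through some point $(\tau_0,\hat\tau_0)$, $\tau_0\in E$, on which $\Phi=0$.

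\medskip\noindent{\it Step 3: a bound for the continuation.}
For an integer $M\geqslant M_0$, let $V_M$ be the fine component of $\{p<M\}\setminus Z'$ in $B$ containing $\tau_0$. Restrict $s_0$ to a fine domain in $V_M$ containing $\tau_0$. Let $\mathcal Y$ be the union of the graphs of all sheets over subdomains of $V_M$ that are joined to $s_0$ by a finite chain of such sheets, each meeting the next.

By Step~2, $\Phi=0$ on $\mathcal Y$. The projection $T$ of $\mathcal Y$ to $\widehat Y$ is connected in the ordinary topology and contains $\hat\tau_0$. Put $R:=C_0+\sqrt{2M}$. Since $\Phi=0$ and $p(\tau)<M$,
\begin{equation}\label{eq:trap}
p(\sigma)>M\geqslant M_0\quad\mbox{for all }\sigma\in T\mbox{ with }|z(\sigma)|\geqslant R .
\end{equation}

We claim that $|z|\leqslant R+1$ on $T$. Otherwise, take $\sigma_1\in T$ with $|z(\sigma_1)|>R+1$, and let $O$ be its component in $\{p>M_0\}$. By Lemma~\ref{lem:trap}, $|z|>R$ on the closure of $O$. By (\ref{eq:trap}), $T$ then misses the boundary of $O$. Hence $T\subset O$, which is impossible because $|z(\hat\tau_0)|\leqslant C_0$.

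\medskip\noindent{\it Step 4: the continuation covers $V_M$.}
The projection of $\mathcal Y$ to $V_M$ is finely open. It is also finely closed in $V_M$. Indeed, for $\tau_1\in V_M$, equation (\ref{eq:one}) has only finitely many solutions in the compact set $\{|z|\leqslant R+1\}$, since all solutions are simple. For $\tau$ finely close to $\tau_1$, every solution in that compact set lies on one of the corresponding sheets. If $\tau_1$ is finely adherent to the projection, one of these sheets therefore meets $\mathcal Y$, and so is contained in $\mathcal Y$.

Thus $\mathcal Y$ projects onto $V_M$. By (\ref{eq:one}) and Step~3,
\begin{equation}\label{eq:grad}
|u|\leqslant C\sqrt M\quad\mbox{on }V_M,
\end{equation}
with $C$ independent of $M$.

\medskip\noindent{\it Step 5: approaching an atom.}
The sets $V_M$ increase. Their union is finely open and finely closed in the fine domain $B\setminus Z'$, because $p$ is finite and finely continuous there. So the union is all of $B\setminus Z'$.

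Take an atom $y\in B$. Apply (F$_3$) to $y$, $Z'$, $U$, and the countably many fine components of all the sets $\{p<M\}\setminus Z'$. On a ray thus obtained, fix a point $x\in B$. Then $x\in V_M$ for all large $M$.

Since $p$ is lower semicontinuous and $p(y)=\infty$, there is a first point $x_M$ on the segment from $x$ to $y$ at which $p=M$. The fine components of $\{p<M\}\setminus Z'$ partition $[x,x_M)$ into relatively open sets, so $[x,x_M)\subset V_M$. Integrating (\ref{eq:grad}) along this segment gives
\[
M-p(x)\leqslant C\sqrt M .
\]
This is false for large $M$, and the theorem is proved.\hfill$\square$

\section{Proof of Theorem~\ref{th:unique}}\label{sec:pf1}

Small sequences exist, so $\mathcal G$ is nonempty by Lemma~\ref{lem:exist}. Suppose that $\la\xi,\xi\ra>0$ for some $\xi\in\mathcal G$, and fix an archimedean place $v$.

By Lemma~\ref{lem:bessel}, $\nu_v$ is a purely atomic probability measure. It has $d_Q$ atoms of mass $a_Q$ for each $Q$, so (\ref{eq:bessel}) is precisely (\ref{eq:rapid}). By (\ref{eq:metric}), $\Delta p_v+2\pi\nu_v$ is a positive multiple of the curvature of the canonical metric. In suitable linear coordinates on the universal covering of $A(\mathbb C_v)$, it therefore equals $\Delta|z|^2$.

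Theorem~\ref{th:rigid} now shows that $E_v$ is polar. But by Lemma~\ref{lem:slack}, $E_v$ supports the probability measure $\mu_v$, whose energy is finite. This contradiction proves that $\la\xi,\xi\ra=0$ for every $\xi\in\mathcal G$.

Let $\xi,\xi'\in\mathcal G$. Their midpoint also belongs to $\mathcal G$, so (\ref{eq:norm}) gives
\[
0=\Bigl\la\frac{\xi+\xi'}2,\frac{\xi+\xi'}2\Bigr\ra=\frac14\,\|\xi-\xi'\|^2 .
\]
By (G$_3$), $\xi$ and $\xi'$ have the same measure components, and $w_\xi=w_{\xi'}$. Finally, $G(\xi)=G(\xi')$ yields $H_\xi=H_{\xi'}$.\hfill$\square$

\section{Proof of Theorem~\ref{th:equi}}\label{sec:pf2}

By Lemma~\ref{lem:exist} and Theorem~\ref{th:unique}, $P_n/d_n\to\xi$ vaguely. This proves the assertions on the archimedean places and on $w_{P_n}/d_n$. It also shows that $d_n^{-1}\pi_{v*}\eps_{P_n}\to\mu_v$ for every finite $v$.

The vector measures $\xi_n=d_n^{-1}P_n^{1/d_n}$ tend vaguely to $\xi$ as well. Upper semicontinuity and $\la\xi,\xi\ra=0$ give
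\[
\limsup_n\,\la\xi_n,\xi_n\ra\leqslant0,\qquad\limsup_n\,\la\xi_n,\xi\ra\leqslant0 .
\]
Together with (\ref{eq:disc}), the first inequality gives $I(P_n)=o(d_n^2)$ and $\la\xi_n,\xi_n\ra\to0$. The second then gives $\|\xi_n-\xi\|\to0$ by (\ref{eq:norm}).

It remains to consider a finite place $v$ and a vague cluster point $\mu$ of $d_n^{-1}\eps_{P_n}$ on $X_v$. The set $X_v\setminus Y_v$ is a union of open balls $\{x:i_v(x,y)>\epsilon\}$, where $y\in X(\mathbb C_v)$ and $\epsilon>0$. Any two points of such a ball satisfy $i_v>\epsilon$.

If $\mu(X_v\setminus Y_v)>0$, then by inner regularity one of these balls has positive measure. For infinitely many $n$ it contains a fixed positive proportion of $P_n$, so that $I(P_n)\geqslant c\,d_n^2$. This has just been excluded. Hence $\mu$ is supported by $Y_v$, and $\mu=\pi_{v*}\mu=\mu_v$.\hfill$\square$

\end{document}
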